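\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\bdry}{\partial\Omega}
\newcommand{\Aclass}{\mathcal{A}}
\newcommand{\Bop}{\mathcal{B}}
\newcommand{\Cop}{\mathcal{C}}
\newcommand{\Qop}{\mathcal{Q}}
\newcommand{\Rop}{\mathcal{R}}
\newcommand{\Poin}{\mathcal{P}}
\newcommand{\Res}{\mathcal{Z}}

\begin{document}
\title[Hearing the Shape of an Elastic Body]{Mode Conversion in Elastodynamics and Hearing the Shape of an Elastic Body}
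\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}
\label{section:intro}

A homogeneous isotropic solid fills a bounded convex domain $\Omega\subset\RR^3$ whose boundary is smooth and has positive Gauss curvature. We call such a domain a \emph{body} and write $\nu$ for its outer unit normal. The time-harmonic vibrations of the solid are the solutions of
\begin{equation}
\label{eigenproblem}
-\nabla\cdot\sigma(u)=\rho\,\omega^2u,\qquad \Bop u=0,
\end{equation}
where $\sigma(u)=\lambda(\nabla\cdot u)I+\mu(\nabla u+\nabla u^T)$ is the stress. The density $\rho$ and the Lam\'e parameters $\lambda,\mu$ are positive constants. The boundary is either clamped, $\Bop u=u|_{\bdry}$, or free, $\Bop u=\sigma(u)\nu|_{\bdry}$. We fix the material and one of the two boundary conditions. The \emph{spectrum} of $\Omega$ is the sequence of eigenfrequencies $0\leq\omega_1\leq\omega_2\leq\cdots$ of \eqref{eigenproblem}, listed with multiplicity.

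The inverse spectral problem of elasticity asks whether the spectrum determines $\Omega$ up to congruence. It is the question of Kac \cite{Kac} for the Lam\'e system, and it is posed in this form in \cite{Liu}. We answer it for generic real-analytic bodies.

For $\delta>0$ take the Hilbert space of real functions on $S^2$ whose expansions $h=\sum h_l$ in spherical harmonics satisfy $\sum e^{2\delta l}\|h_l\|_{L^2}^2<\infty$. The support functions of bodies form an open subset $\Aclass_\delta$ of this space. Its members have analytic boundaries, and every body with analytic boundary belongs to some $\Aclass_\delta$. The ratio of the compressional speed to the shear speed is
$$
\kappa=\sqrt{(\lambda+2\mu)/\mu}>\sqrt2 .
$$

\begin{Theorem}
\label{thm:main}
Let $\kappa$ be irrational and let $\delta>0$. There is a dense $G_\delta$ subset of $\Aclass_\delta$ in which any two bodies with the same spectrum are congruent. This holds for clamped and for free boundaries.
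\end{Theorem}

No symmetry is assumed, no length is given in advance, and the bodies need not be close to a ball or to each other. The hypothesis on $\kappa$ excludes countably many values of Poisson's ratio. It admits the Poisson solid $\lambda=\mu$.

The generic set is described by two explicit conditions, (G1) and (G2) of section~\ref{section:generic}. They make sense for smooth bodies, and analyticity enters only in passing from the next statement to Theorem~\ref{thm:main}. A \emph{diameter} is a chord of maximal length.

\begin{Theorem}
\label{thm:jets}
Let $\kappa$ be irrational. Suppose that two bodies satisfy \emph{(G1)} and \emph{(G2)} and have the same spectrum. Then, after a congruence, they have a common diameter, and their boundaries have contact of infinite order at both of its ends.
\end{Theorem}

Both theorems compare generic bodies with one another. We do not exclude that a generic body has the spectrum of a non-generic one, and we prove nothing for rational $\kappa$.

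The earlier results on this problem that we know of come from eigenvalue asymptotics. The first two coefficients give the volume and the surface area; see Safarov and Vassiliev \cite{SV} and Capoferri, Friedlander, Levitin and Vassiliev \cite{CFLV}. By the isoperimetric inequality the ball is determined by its spectrum, an application pointed out by Liu \cite{Liu}. We know of no previous uniqueness theorem for an infinite-dimensional family of elastic shapes. Ilmavirta, de Hoop and Katsnelson \cite{IHK} prove spectral rigidity of radial wave speeds in a ball. Trace formulas with mode conversion were derived formally for plane bodies by Tanner and S{\o}ndergaard \cite{TS}.

The closest results concern the Laplacian. Zelditch \cite{Z} proved that the spectrum is injective on a generic class of analytic plane domains with a mirror symmetry. Hezari and Zelditch \cite{HZ} did the same in $\RR^n$ for domains with the $n$ mirror symmetries of an ellipsoid. From these papers we take the plan of recovering Taylor coefficients from the wave invariants of a bouncing ball orbit, computed by the multiple reflection expansion of Balian and Bloch \cite{BB}.

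The idea which lets us dispense with symmetry is due to Hansen and Uhlmann \cite{HU}. They split the Cauchy data of an elastic wave according to mode and direction. With the resulting polarization filters they follow compressional and shear singularities separately through the Dirichlet-to-Neumann map, and so recover the travel times of a medium of known shape. We write the wave trace as a boundary trace of that map, or of its inverse, and apply the same splitting. When $\kappa$ is irrational, the period of a ray which bounces along the diameter tells how many of its chords are shear chords. We use the rays with one or two of them. Their wave invariants are algebraic functions of the Taylor coefficients of the boundary. We continue these functions to parameter values at which the rays degenerate, and read the Taylor coefficients from the leading poles.

Section~\ref{section:trace} contains the trace formula and section~\ref{section:generic} the generic properties of closed rays. The wave invariants of the diameter are described in section~\ref{section:diameter} and their poles in section~\ref{section:degenerate}. The theorems are proved in section~\ref{section:proof}. A trigonometric lemma is postponed to section~\ref{section:lemma}.

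\section{Singularities of the Wave Trace}
\label{section:trace}

Choose units in which $\rho=\lambda+2\mu=1$. The compressional and shear modes, $m=P$ and $m=S$, then have slownesses $w_P=1$ and $w_S=\kappa$. Let $\Cop u$ be that one of the boundary values $u$, $\sigma(u)\nu$ which is not $\Bop u$. Put $\epsilon=-1$ for a clamped and $\epsilon=1$ for a free boundary. Define $\Lambda:\Bop u\mapsto\Cop u$, where $u$ solves $\partial_t^2u=\nabla\cdot\sigma(u)$ in $\RR\times\Omega$ and vanishes in the distant past. Our spectral invariant is the distribution
$$
\Theta(t)=2\sum_j\omega_j\sin\omega_jt,\qquad t>0 .
$$

A \emph{leg} is an oriented chord of $\Omega$, or an oriented geodesic arc of $\bdry$, labelled with a slowness $w\in\{1,\kappa\}$. On a free boundary an arc may also carry the Rayleigh slowness $w_R>\kappa$. The travel time of a leg is $w$ times its length. Its \emph{tangential slowness} $\xi$ at an endpoint is $w$ times the projection of its unit tangent to $T\bdry$. A \emph{ray} is a finite chain of legs obeying Snell's law, i.e., the two values of $\xi$ agree at each junction. A ray leads from the covector $(t,x,-\omega,\omega\xi)\in T^*(\RR\times\bdry)$, $\omega\neq0$, formed with its initial data, to the covector formed with its final data, the same $\omega$, and the time of arrival.

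A ray is \emph{closed} if its initial and final values of $(x,\xi)$ agree. Its travel time is then called its \emph{period}. Closed rays which differ only in the starting point are identified. A \emph{polygon} is a closed ray made of chords. Its vertices $x_0,\dots,x_{N-1}$ form a critical point on $(\bdry)^N$ of
\begin{equation}
\label{phase}
\Phi=\sum_{i\bmod N}w_i|x_{i+1}-x_i| .
\end{equation}
The polygon is \emph{nondegenerate} if this critical point is.

We quote the theorem on propagation of singularities for the Lam\'e system in the form which it takes in a strictly convex domain. Transversal reflection and Rayleigh waves were treated by Taylor \cite{T1,T2}. The glancing regions were treated by Yamamoto \cite{Y1}, building on \cite{MS}; see also \cite{Y2}.

\begin{Proposition}
\label{propagation}
Let $f$ be a compactly supported distribution on $\RR\times\bdry$. Every point of $\WF(\Lambda f)\setminus\WF(f)$ is reached by a ray which starts in $\WF(f)$.
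\end{Proposition}

A change of mode requires $|\xi|\leq1$, so it is adjacent to a shear chord whose length is bounded below. Between two changes of mode a ray is a billiard trajectory or a geodesic. By the compactness of generalized billiard trajectories \cite[Section~24.3]{Ho}, a sequence of rays with bounded travel times has a subsequence which converges to a ray or to a point. The closed graph theorem therefore turns Proposition~\ref{propagation} into a statement on the kernel $\Lambda(t;x,y)$: for $t>0$ its wavefront relation contains only pairs joined by a ray.

Next we examine plane waves at a boundary point $x$. Fix a tangent vector $\xi$ with $|\xi|<1$ and put $q_m=(w_m^2-|\xi|^2)^{1/2}$. For $k=\xi\mp q_m\nu$ let $\pi_m^\pm$ be the orthogonal projector onto $\CC k$ if $m=P$, and onto $k^\perp$ if $m=S$. Let $E_m^\pm$ be the space of waves of frequency $1$ with wave vector $k$ and displacement in the range of $\pi_m^\pm$. The waves in $E^+=E_P^+\oplus E_S^+$ are \emph{outgoing}, and those in $E^-=E_P^-\oplus E_S^-$ are \emph{incoming}. The Cauchy data of the four spaces give the splitting of $\CC^6$ in \cite[Lemma~5.1]{HU}. We use two Hermitian forms, evaluated at $x$:
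\begin{align*}
[u,u']&=\ii\big(\sigma(u)\nu\cdot\bar u'-u\cdot\sigma(\bar u')\nu\big),\\
\beta_\omega(u,u')&=\sigma(u)\nu\cdot\partial_\nu\bar u'+\partial_\nu u\cdot\sigma(\bar u')\nu-\sigma(u):\nabla\bar u'+\omega^2u\cdot\bar u' .
\end{align*}
Let $u,u'$ have wave vectors $k,k'$. Since $\ii\sigma(u)k=-u$ and $k'-k$ is normal, substitution gives
\begin{equation}
\label{beta-flux}
\beta_1(u,u')=-(k\cdot\nu)\,[u,u'] .
\end{equation}
Both forms are Hermitian, so the four spaces are mutually orthogonal for $[\,,]$. On $E_m^\pm$ one computes $[u,u']=\pm2q_mw_m^{-2}\,u\cdot\bar u'$. Thus $[\,,]$ is definite on $E^\pm$. It vanishes on the kernels of $\Bop$ and of $\Cop$, so $\Bop$ and $\Cop$ are isomorphisms from $E^\pm$ to $\CC^3$.

Let $\ell^\pm$ map displacement to traction on $E^\pm$, and put $z=\frac\ii2(\ell^+-\ell^-)$. Let $\Pi_m$ be the polarization filter which sends the displacement of an outgoing wave to that of its $E_m^+$ component. For $a\in\CC^3$ let $u_a\in E^+\oplus E^-$ be the wave with $\Bop u_a=0$ whose incoming part has displacement $a$. Denote by $ra$ the displacement of its outgoing part. The reflection matrices are $R_{mm'}=\Pi_mr\pi_{m'}^-$. Define a matrix $b$ by
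$$
(x\cdot\nu)\,\beta_1(u,u')=b\,\Cop u\cdot\overline{\Cop u'}\quad\text{when $\Bop u=\Bop u'=0$.}
$$
Finally, let $\tilde ra$ be the displacement of the wave $\tilde u\in E^+$ with $\epsilon\ii\,\Bop\tilde u=b\,\Cop u_a$.

\begin{Lemma}
\label{plane-waves}
The matrix $z$ is positive definite, and
\begin{equation}
\label{filter}
w_m^2\pi_m^+z=q_m\Pi_m,\qquad
\Pi_m\tilde r\pi_{m'}^-=(x\cdot\nu)(q_m+q_{m'})R_{mm'} .
\end{equation}
At $\xi=0$ we have $r=\epsilon I$. With nonzero constants $C_1,C_2$,
\begin{equation}
\label{conversion}
R_{SP}=C_1\,\xi\otimes\nu+O(|\xi|^2),\qquad R_{PS}=C_2\,\nu\otimes\xi+O(|\xi|^2).
\end{equation}
If $\xi\neq0$ then $\|R_{PP}\|<1$. If $R_{PP}=0$ then $|\xi|$ is algebraic over $\QQ(\kappa)$.
\end{Lemma}

\begin{proof}
Orthogonality of $E^+$ and $E^-$ means that $\ell^-$ is the adjoint of $\ell^+$. Hence $[u,u']=2zu\cdot\bar u'$ on $E^+$. This proves positivity, and taking $u'\in E_m^+$ gives the first identity in \eqref{filter}.

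For the second let $u=u_a$ have incoming part in $E_{m'}^-$. Let $u'$ satisfy $\Bop u'=0$ and have an arbitrary element of $E_m^+$ as its outgoing part. The only spaces in which both waves have components are $E_{m'}^-$ and $E_m^+$, and $[u,u']=0$. So \eqref{beta-flux} gives $\beta_1(u,u')=(q_m+q_{m'})[u_m,u'_m]$, where the subscript denotes the $E_m^+$ component. On the other hand,
$$
[\tilde u_m,u'_m]=[\tilde u,u']=\epsilon\ii\,\Bop\tilde u\cdot\overline{\Cop u'}=(x\cdot\nu)\,\beta_1(u,u').
$$
The identity follows.

At $\xi=0$ we have $\ell^-=-\ell^+$, so $r=\epsilon I$. The classical formula for the reflection of a compressional wave \cite[Chapter~5]{A} is $\|R_{PP}\|=|d_1-d_2|/(d_1+d_2)$, where
$$
(d_1,d_2)=(q_Pq_S,\,|\xi|^2)\quad\text{or}\quad\big((\kappa^2-2|\xi|^2)^2,\,4|\xi|^2q_Pq_S\big)
$$
for a clamped or a free boundary, respectively. This gives the last two assertions. It also shows that $1-\|R_{PP}\|^2$ vanishes to exactly second order at $\xi=0$. Since $[u_a,u_a]=0$, reflection is unitary for the definite forms on $E^\mp$. Therefore $R_{SP}$ and $R_{PS}$ vanish to exactly first order. Equivariance under the orthogonal group of the tangent plane forces their linear terms to be as in \eqref{conversion}.
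\end{proof}

Given a polygon, let $(x_0,\dots,x_{N-1})$ vary near its vertices. Let $\pi_i$ be the polarization projector for the direction and the mode of the chord from $x_i$ to $x_{i+1}$. Put
$$
X_i=\frac{w_i^2\,\pi_i\,z\,r\,\pi_{i-1}}{|x_{i+1}-x_i|},\qquad
\tilde X_i=\frac{w_i^2\,\pi_i\,z\,\tilde r\,\pi_{i-1}}{|x_{i+1}-x_i|},
$$
where $z,r,\tilde r$ are evaluated at $x_i$ and at the tangential slowness of the arriving chord. Let $m'$ and $m$ be the arriving and the departing mode. By \eqref{filter}, wherever $\partial_{x_i}\Phi=0$,
\begin{equation}
\label{vertex}
X_i=\frac{q_mR_{mm'}}{|x_{i+1}-x_i|},\qquad \tilde X_i=(x_i\cdot\nu)(q_m+q_{m'})X_i .
\end{equation}
On the polygon itself $(q_m+q_{m'})\nu=w_{i-1}e_{i-1}-w_ie_i$, where $e_i$ is the unit direction of the $i$th chord. Summation by parts over a primitive period $T^\sharp$ gives
\begin{equation}
\label{virial}
\sum_i(x_i\cdot\nu)(q_m+q_{m'})=T^\sharp .
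\end{equation}

The next result is an elastic version of the trace formula of Guillemin and Melrose \cite{GM}. For the reduction of scalar wave traces to the boundary by variational formulas see \cite{HZ2}.

\begin{Proposition}
\label{trace-formula}
The singular support of $\Theta$ consists of periods of closed rays. Suppose that the closed rays of period $T$ are finitely many nondegenerate polygons with $|\xi|<1$ at all vertices. Let $\chi\in C_c^\infty(\RR)$ equal $1$ near $T$ and have small support. Then, as $\omega\to+\infty$,
\begin{equation}
\label{trace}
\int e^{\ii\omega t}\chi\Theta\,dt=\ii\omega\sum_\gamma\Big(\frac{\omega}{2\pi\ii}\Big)^{N}\int_{(\bdry)^N}e^{\ii\omega\Phi}a\,dS+O(\omega^{-\infty}).
\end{equation}
The sum is over these polygons, and $N,\Phi,a$ depend on $\gamma$. The symbol $a\sim\sum_{j\geq0}\omega^{-j}a_j$ is supported near the critical point. Close to that point,
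\begin{equation}
\label{amplitude}
a_0=\sum_l\tr\big(X_{N-1}\cdots\tilde X_l\cdots X_0\big),
\end{equation}
where $l$ runs through the vertices of one primitive period.

Write $\bdry$ near each vertex as the graph of a function $f$ with variable $y_i$. Then $a_j$ is a polynomial in the derivatives of $f$ of orders $2,\dots,j+1$ at the points $y_i$. Its coefficients are analytic functions of the $y_i$, $f(y_i)$, $\nabla f(y_i)$ which are algebraic over $\QQ(\kappa)$ and do not depend on the body.
\end{Proposition}

\begin{proof}
Let $u_j$ be real orthonormal eigenfunctions. Integrating the divergence of
$2\sigma(u_j)(x\cdot\nabla)u_j-\big(\sigma(u_j):\nabla u_j-\omega_j^2|u_j|^2\big)x$
gives Rellich's identity
$$
2\omega_j^2=\int_{\bdry}(x\cdot\nu)\,\beta_{\omega_j}(u_j,u_j)\,dS .
$$
The boundary condition expresses $\nabla u_j$ through $\Cop u_j$ and, in the free case, its tangential derivatives. So the right side is $\langle\mathbf b(\omega_j)\Cop u_j,\Cop u_j\rangle$. Here $\mathbf b$ is a differential operator on $\RR\times\bdry$, with $\omega^2$ standing for $-\partial_t^2$. It has order $0$ in the clamped case and order $2$ in the free case, and its principal symbol at $\omega=1$ is $b$. Green's formula gives, for $t>0$,
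$$
\Lambda(t;x,y)=\epsilon\sum_j\frac{\sin\omega_jt}{\omega_j}\,\Cop u_j(x)\otimes\Cop u_j(y).
$$
Consequently
\begin{equation}
\label{boundary-trace}
\Theta(t)=\epsilon\int_{\bdry}\tr(\mathbf b\Lambda)(t;x,x)\,dS(x).
\end{equation}
The bound on the wavefront relation of $\Lambda$ now proves the first assertion. It also shows that near $T$ we need $\Lambda$ only microlocally near the pairs $(\eta_T,\eta)$, where $\eta$ is the initial covector of a closed ray of period $T$ and $\eta_T$ is its translate in time.

We work in the region $|\xi|<1$, and $\equiv$ denotes microlocal equality modulo smooth terms. Near a graph $x_3=f(y)$ use $x_n=\pm(x_3-f(y))$ as the normal variable. The wave equation takes the form $(D_n^2+P_1D_n+P_2)u=0$ with tangential operators $P_1,P_2$ independent of $x_n$. By the decoupling of \cite[Sections~2--4]{HU}, a solution with only outgoing, or only incoming, singularities satisfies $D_nu\equiv\Qop^\pm u$. Here $\Qop^\pm$ are pseudo-differential solutions of $\Qop^2+P_1\Qop+P_2\equiv0$ whose principal symbols have the outgoing, or incoming, roots as eigenvalues. The two sets of roots are disjoint, so the lower order symbols are determined recursively by uniquely solvable Sylvester equations. By induction the $j$th of them depends on $f$ in the way asserted for $a_j$, with $\xi$ as an additional variable. This kind of dependence is preserved by composition and by inversion of elliptic operators.

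The traction of such a solution is $\Lambda^\pm u$, where $\Lambda^\pm$ has principal symbol $\omega\ell^\pm$. Write $\Bop u\equiv B^\pm u$ and $\Cop u\equiv C^\pm u$, so that $B^\pm$ and $C^\pm$ are $I$ and $\Lambda^\pm$ in some order. Put
$$
Z=\Lambda^+-\Lambda^-,\quad \Rop=-(B^+)^{-1}B^-,\quad \tilde\Rop=(B^+)^{-1}\mathbf b\,(C^-+C^+\Rop).
$$
Their principal symbols are $-2\ii\omega z$, $r$ and $\epsilon\ii\omega\tilde r$.

The retarded fundamental solution in $\RR^3$ has the Fourier transform $\kappa^2g_SI+\omega^{-2}\nabla\nabla(g_S-g_P)$, where $g_m=e^{\ii w_m\omega|x|}/4\pi|x|$. For $x\neq0$ this is $\Gamma_P+\Gamma_S$ with
\begin{equation}
\label{kupradze}
\Gamma_m=w_m^2\,g_m\,\big(\pi_m+O(\omega^{-1})\big).
\end{equation}
Here $\pi_m$ is the polarization projector for the direction $x$, and the bracket is a polynomial in $1/\omega$ with coefficients algebraic in $x$.

Let $\varphi$ be a distribution on $\RR\times\bdry$ with wavefront set close to one covector with $|\xi|<1$. Let $u$ be the retarded single layer potential with density $Z\varphi$. It is continuous across the boundary, and its inner minus its outer traction is $Z\varphi$. Near $\WF(\varphi)$ its singularities move away from the boundary on both sides. Those on the outside cross the boundary in the same sense as incoming waves. Hence the two tractions there are $\Lambda^+u$ and $\Lambda^-u$, and ellipticity of $Z$ gives $u\equiv\varphi$. By convexity, the only other singularities of the Cauchy data of $u$ lie at the far ends of the compressional and shear chords issuing from $\WF(\varphi)$. There the displacements are $G_m\varphi$ with $G_m=\Gamma_mZ$, and the waves are incoming. Therefore
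\begin{equation}
\label{recursion}
\Lambda B^+\varphi\equiv C^+\varphi+\sum_m\big(C^-+\Lambda B^+\Rop\big)G_m\varphi ,
\end{equation}
provided $|\xi|<1$ at the far ends. Without this proviso, the term with index $m$ still has the form $\psi-\Lambda\psi'$, where $\psi$ and $\psi'$ are singular only at the far ends of the chords of mode $m$.

Start at $\eta$ and iterate \eqref{recursion}. Discard a term whenever the covector which it has reached is not $\eta_T$ and is not joined to $\eta_T$ by a ray. By Proposition~\ref{propagation} such a term is smooth near $\eta_T$. The remaining terms follow closed rays of period $T$, so the proviso holds and the iteration terminates. Near $(\eta_T,\eta)$ we obtain
$$
\Lambda\equiv\sum(C^-+C^+\Rop)\,G_{m_{N-1}}\Rop\cdots\Rop\,G_{m_0}(B^+)^{-1},
$$
summed over the rays from $\eta$ to $\eta_T$.

Insert this into \eqref{boundary-trace}. The operators and the microlocal cutoffs can be taken to commute with translations in time, so we may Fourier transform in $t$. By cyclicity of the trace, each term is the trace of a product of the kernels $\Gamma_{m_i}(x_{i+1}-x_i)$ separated by the operators $Z\Rop$, except that $Z\tilde\Rop$ stands at the starting vertex. Apply each of these operators to the kernel of the arriving chord, using the expansion of a pseudo-differential operator on an oscillatory function. The term of relative order $\omega^{-j}$ in that expansion involves at most $j+1$ derivatives of the phase. Summing over the starting vertices and using \eqref{kupradze}, we get \eqref{trace}, \eqref{amplitude} and the description of $a_j$.
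\end{proof}

Suppose that the only closed ray of period $T$ is the $n$th iterate of a primitive compressional polygon, and that this iterate is nondegenerate. Let $\Poin$ be the linearized Poincar\'e map of the primitive polygon, and let $R$ be the product of the numbers $\|R_{PP}\|$ over its vertices. On $\bdry\times\bdry$ we have $|\det\partial_x\partial_y|x-y||=q_P(x)q_P(y)/|x-y|^2$. Hill's formula \cite{BT} states that $|\det\Phi''|$ is $|\det(I-\Poin^n)|$ times the product of these determinants over all chords. Stationary phase, \eqref{vertex} and \eqref{virial} give
\begin{equation}
\label{leading}
\lim_{\omega\to\infty}\frac1\omega\Big|\int e^{\ii\omega t}\chi\Theta\,dt\Big|=\frac{T^\sharp R^n}{|\det(I-\Poin^n)|^{1/2}} .
\end{equation}

\section{Closed Rays in Generic Bodies}
\label{section:generic}

From now on $\kappa$ is irrational. Let $\KK$ be the algebraic closure of $\QQ(\kappa)$ in $\CC$. It is countable. The word \emph{independent} will mean algebraically independent over $\KK$.

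A closed ray $\gamma$ defines a positive measure $m_\gamma$ on $\bdry$. Each junction contributes a point mass equal to the size of the jump of $we$, where $e$ is the unit tangent. Each arc contributes $w\,\mathrm{II}(e,e)\,ds$, where $\mathrm{II}$ is the second fundamental form. The support of $m_\gamma$ is $\gamma\cap\bdry$.

The $3$-jet of $\bdry$ at a point is described by twelve numbers: three for the point, two for the normal, and seven Taylor coefficients of orders $2$ and $3$. We take the latter in an orthonormal frame whose entries are algebraic over those of the normal. A body is called \emph{generic} if it has the following properties.

\begin{enumerate}
\item[(G1)] If closed rays $\gamma,\gamma'$ have periods $T,T'$ with $T/T'\in\KK$, then $m_\gamma/T=m_{\gamma'}/T'$.
\item[(G2)] The $3$-jets of $\bdry$ at any $n$ distinct points generate a field of transcendence degree at least $10n$ over $\KK$.
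\end{enumerate}

The proof of the next statement follows the transversality method which Petkov and Stoyanov \cite{PS} developed for ordinary billiards.

\begin{Proposition}
\label{residual}
The generic bodies contain a dense $G_\delta$ subset of $\Aclass_\delta$.
\end{Proposition}

\begin{proof}
We use the following consequence of the Sard--Smale theorem \cite{Sm}. Let $M$ be a finite-dimensional manifold, and let $G$ be a smooth map on an open subset of $\Aclass_\delta\times M$ which is transversal to a submanifold of its finite-dimensional target. Then so is $G(h,\cdot)$ for all $h$ outside a meagre set.

Parametrize $\bdry$ by its normal, $x=h\nu+\nabla h$. Subdivide the arcs of a closed ray into pieces shorter than the injectivity radius. The ray then is a critical point of a function $W(h,\cdot)$ on an open subset of $(S^2)^N$, namely a weighted sum of Euclidean and geodesic distances. There are countably many such functions $W$, and they are smooth in all variables. A variation $\dot h$ moves the boundary with normal velocity $\dot h$. By the first variation of length and Snell's law, $d_hW(\dot h)=\int\dot h\,dm_\gamma$ at the ray.

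For two such functions and a real $k\in\KK$ consider $G=W(h,y)-kW'(h,y')$ on the open set where $d_hG\neq0$. Outside a meagre set of $h$, zero is a regular value of $G(h,\cdot)$ there. A pair of closed rays with $T=kT'$ is a critical zero, so $d_hG=0$ at this pair. Spherical polynomials are dense in $C(S^2)$, and hence $m_\gamma=km_{\gamma'}$. This proves (G1).

The $3$-jet of $h$ at $\nu$, including its base point, and the $3$-jet of $\bdry$ at $x$ are algebraic functions of one another, by the Legendre transformation. By Hermite interpolation, the map which sends $h$ and $n$ distinct normals to the $n$ jets of $h$ is a submersion to a space of dimension $12n$. If (G2) fails, then these jets lie in a real algebraic set of dimension less than $10n$ defined over $\QQ(\kappa)$. There are countably many such sets. Each is a finite union of manifolds of codimension greater than $2n=\dim(S^2)^n$. Outside a meagre set of $h$ they are all avoided.
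\end{proof}

\begin{Lemma}
\label{independence}
Let $\gamma$ be a polygon in a generic body. Then the coordinates of its distinct vertices, together with the Taylor coefficients of orders $2$ and $3$ there, are independent. Moreover $\gamma$ is nondegenerate.
\end{Lemma}

\begin{proof}
By Snell's law the normals are algebraic over the field generated by $\KK$ and the vertices. So (G2) gives the first claim. The Hessian of \eqref{phase} is a matrix which depends algebraically on the vertices alone, minus the block diagonal matrix with blocks $(q_m+q_{m'})\mathrm{II}(x_i)$. Its determinant is a polynomial in the second fundamental forms. This polynomial is nonzero, as one sees by taking all the forms equal to a large multiple of the identity. By independence it does not vanish at the actual values.
\end{proof}

A \emph{normal path} is a billiard path with distinct vertices which is perpendicular to $\bdry$ at both ends. Let $\ell$ be its length. A ray can run back and forth along it, choosing its mode freely for each traversal. The closed rays so obtained have the periods
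\begin{equation}
\label{periods}
(p+s\kappa)\ell,\qquad p,s\in\{0,1,2,\dots\},\quad p+s\in\{2,4,6,\dots\}.
\end{equation}
The period determines $p$ and $s$. A diameter is a normal path with one chord.

\begin{Lemma}
\label{normal-path}
Let $\Omega$ be generic and $L>0$. Suppose that $\KK L$ contains infinitely many periods with pairwise irrational ratios. Then the closed rays with period in $\KK L$ are exactly those which run along one normal path. If $\ell$ is its length, then \eqref{leading} holds at $T=2n\ell$ with $T^\sharp=2\ell$ and $0<R\leq1$. Moreover $R=1$ if and only if the path is a single chord.
\end{Lemma}

\begin{proof}
By (G1) all closed rays with period in $\KK L$ have the same normalized measure $m_\gamma/T$. If one of them contains an arc, then all do. All arcs of one ray have the same slowness, because an arc with $w>1$ can be continued only by an arc with the same $w$. So we find two of these rays whose arcs have the same slowness $w$ and whose periods have an irrational ratio. The nonatomic parts of both measures have densities which are integer multiples of $w\,\mathrm{II}(e,e)$. This contradicts (G1). Hence all the rays are polygons with one common vertex set. Its coordinates are independent by Lemma~\ref{independence}.

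Suppose that a ray passes from $y$ through $x$ to $y'$ with slownesses $w,w'$. Associate with this passage the function $a=w1_{\{y\}}+w'1_{\{y'\}}$ on the vertices other than $x$. Snell's law says that $\nu(x)$ is parallel to $\sum_va(v)e_v$, where $e_v=(x-v)/|x-v|$. For two passages $a,a'$ through $x$ we get
$$
\sum_{v<v'}\big(a(v)a'(v')-a(v')a'(v)\big)\,e_v\times e_{v'}=0 .
$$
The left side is an analytic algebraic function on the connected space of configurations of distinct points. It vanishes at a configuration with independent coordinates, and therefore it vanishes identically. Thus the $e_v$ may be taken to be arbitrary distinct unit vectors. Changing their signs isolates the individual terms, so $a$ and $a'$ are proportional.

It follows that every vertex has one or two neighbours. At a vertex with two neighbours no ray turns back, and the ratio of the slownesses on the two chords is the same for all passages. The chords therefore form a cycle or a path. If one of the ratios differs from $1$, then the slowness of every chord is fixed, and all periods are integer multiples of one number. If all ratios are $1$ and the chords form a cycle, then each period is an integer multiple of one of two numbers. Both cases contradict the hypothesis. What remains is a normal path.

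By \eqref{periods} the only closed ray of period $2n\ell$ is the compressional one, and it is nondegenerate. So \eqref{leading} applies. At an interior vertex $|\xi|$ is a nonconstant algebraic function of three vertices, and hence it is not in $\KK$. The claims about $R$ follow from Lemma~\ref{plane-waves}.
\end{proof}

\section{Wave Invariants of the Diameter}
\label{section:diameter}

Let $\Omega$ be generic, with a diameter of length $L$. By (G1) every closed ray with period in $\KK L$ runs along this diameter. Apply a similarity, algebraic over the endpoints, which takes them to $0$ and $(0,0,1)$. Near these points the boundary consists of two caps, numbered $0$ and $1$:
$$
x_3=f_0(x'),\qquad x_3=1-f_1(x''),\qquad x',x''\in\RR^2 .
$$
The functions $f_e$ vanish to second order at $0$. Their $14$ Taylor coefficients of orders $2$ and $3$ are independent by Lemma~\ref{independence}. The distance between points of the two caps is
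\begin{equation}
\label{distance}
D=\big((1-f_0(x')-f_1(x''))^2+|x'-x''|^2\big)^{1/2}.
\end{equation}
Its quadratic part is $D_2=\frac12K_0x'\cdot x'-x'\cdot x''+\frac12K_1x''\cdot x''$, where $K_e=I-f_e''(0)$. The origin is a maximum of $D$, and it is nondegenerate by Lemma~\ref{independence}. So $D_2$ is negative definite.

Diagonalize the definite forms $K_0$ and $K_1^{-1}$ simultaneously and rescale the basis vectors. This gives a real matrix $U$ with
$$
U^TK_0U=U^{-1}K_1U^{-T}=\diag(c_1,c_2).
$$
In the \emph{normal coordinates} $x'=Uy'$, $x''=U^{-T}y''$ we have
\begin{equation}
\label{normal-form}
D_2=\sum_{j=1}^2\Big(\frac{c_j}2\big(y_j'^2+y_j''^2\big)-y_j'y_j''\Big).
\end{equation}
Let $f_{e,\alpha}$ be the Taylor coefficients of $f_e$ in normal coordinates, and put
$$
g_0=(U^TU)^{-1},\qquad g_1=U^TU .
$$
The $14$ independent coefficients above are rational functions of $c_1,c_2$, the four entries of $U$, and the eight $f_{e,\alpha}$ with $|\alpha|=3$. So these $14$ numbers are independent too. In particular $g_1$ is not diagonal, and we can arrange $c_1<c_2<-1$.

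Let $\gamma$ be a closed ray along the diameter with $N$ chords. Use normal coordinates $y=(y_0,\dots,y_{N-1})\in\RR^{2N}$ at its vertices. Half of the vertices lie on each cap, so the Jacobians cancel. We absorb the surface elements into $a$. Write $\Phi_k$ and $a_{j,k}$ for the parts of degree $k$ of $\Phi$ and $a_j$. By \eqref{normal-form} the Hessian of $\Phi$ is $H_\gamma=H_\gamma(c_1)\oplus H_\gamma(c_2)$, where
\begin{equation}
\label{hessian}
(H_\gamma(c)v)_i=w_{i-1}(cv_i-v_{i-1})+w_i(cv_i-v_{i+1}).
\end{equation}
It is negative definite. Define polynomials $Q_{\gamma,n}$ by the formal identity
\begin{equation}
\label{def-Q}
\sum_n\varepsilon^nQ_{\gamma,n}=\Big(\sum_{j,k}\varepsilon^{2j+k}a_{j,k}\Big)\exp\Big(\ii\sum_{k\geq3}\varepsilon^{k-2}\Phi_k\Big),
\end{equation}
and put $\EE_\gamma Q=\exp\big(\frac\ii2H_\gamma^{-1}\partial\cdot\partial\big)Q\big|_{y=0}$.

Let $s\in\{1,2\}$, let $N\geq4$ be even, and put $p=N-s$. The closed rays of period $T=p+s\kappa$ are those along the diameter with $p$ compressional and $s$ shear chords. Stationary phase expands \eqref{trace} as $\pm\ii\omega e^{\ii\omega T}\sum_{n\text{ even}}\omega^{-n/2}I_{N,s,n}$, with a sign depending only on $N$, and with
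\begin{equation}
\label{invariants}
I_{N,s,n}=\sum_\gamma|\det H_\gamma|^{-1/2}\,\EE_\gamma Q_{\gamma,n}.
\end{equation}
These are the wave invariants which we use. The coefficients of $Q_{\gamma,n}$ are polynomials over $\KK$ in $c_1,c_2$, the entries of $U^{\pm1}$, and the $f_{e,\alpha}$ with $3\leq|\alpha|\leq n+2$. This follows from the last part of Proposition~\ref{trace-formula}.

Two rays in \eqref{invariants} are distinguished. For $e=0,1$ let $\gamma^e$ start on cap $e$, traverse $p$ compressional chords, and then traverse $s$ shear chords. It changes mode at the vertices $0$ and $p$. If $s=1$ there are no other rays. If $s=2$ the others have their two shear chords separated by $p_1$ and $p_2$ compressional ones, where $p_1,p_2\geq1$ and $p_1+p_2=p$.

For $i\in\{0,p\}$ let $\xi_i(y)\in\RR^2$ be the linear part of the Euclidean gradient, with respect to vertex $i$, of the length of the shear chord of $\gamma^e$ adjacent to that vertex. A prime on $U$, $f_e$, $a$, $\Phi$ and quantities derived from them will refer to a second body.

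\begin{Lemma}
\label{top-degree}
The following holds for $\gamma=\gamma^e$.
\begin{enumerate}
\item[(a)] We have $a_0=O(|y|^2)$, and $a_{0,2}=C\,\xi_0\cdot\xi_p$ modulo the first derivatives of $\Phi_2$. The constant $C\in\KK\setminus\{0\}$ depends neither on $e$ nor on the body. The congruence has coefficients which are polynomials over $\KK$ in $c$ and $U^{\pm1}$.
\item[(b)] The degree of $Q_{\gamma,l+2}$ is at most $3l+2$. Its part of that degree is $a_{0,2}(\ii\Phi_3)^l/l!$.
\item[(c)] Let $k\geq4$. Suppose that $U'=U$ and that $f_0'-f_0$ and $f_1'-f_1$ vanish to order $k$. Then the degree of $Q'_{\gamma,k+l}-Q_{\gamma,k+l}$ is at most $k+3l+2$. Its part of that degree is $\ii\,a_{0,2}(\Phi_k'-\Phi_k)(\ii\Phi_3)^l/l!$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The gradient $\partial_{x_i}\Phi$ is the difference of the two tangential slownesses at $x_i$. Hence $X_i$ and $\tilde X_i$ differ from the expressions \eqref{vertex} by terms which contain this gradient as a factor, with universal algebraic coefficients. By \eqref{conversion}, the factors at the vertices $0$ and $p$ in each term of \eqref{amplitude} vanish at $y=0$. Modulo the derivatives of $\Phi_2$, the linear parts of $X_0$ and $X_p$ are universal nonzero multiples of $\nu\otimes\xi_0$ and $\xi_p\otimes\nu$. At $y=0$ every other $X_i$ is $\epsilon w_i\pi_i$. The product of the two normals is $(-1)^s$ for both values of $e$. By \eqref{virial} the sum over $l$ in \eqref{amplitude} contributes the factor $T$. This proves (a).

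Call the exponent of $\varepsilon$ in \eqref{def-Q} the weight. A term of weight $n$ which contains $a_{j,k}$ and $q$ factors from the exponent has degree $n-2j+2q$. By (a) the amplitude has weight at least $2$, and each of the $q$ factors has weight at least $1$. For $n=l+2$ this gives $q\leq l$. The degree $3l+2$ is reached only by the term stated in (b).

For (c) we first show that $a'-a$ has weight at least $k$. The function $a_j$ involves at most $j+1$ derivatives of the $f_e$. So $a_j'-a_j$ vanishes to order $k-1-j$ and has weight at least $k-1+j$. This suffices if $j\geq1$. For $j=0$ each factor in \eqref{amplitude}, and each surface element, changes by $O(|y|^{k-1})$. Two factors vanish at $0$, so $a_0'-a_0=O(|y|^k)$.

Let $\ii\Psi$ denote the exponent in \eqref{def-Q}. Then
$$
a'e^{\ii\Psi'}-ae^{\ii\Psi}=(a'-a)e^{\ii\Psi'}+ae^{\ii\Psi}\big(e^{\ii(\Psi'-\Psi)}-1\big).
$$
In weight $k+l$, the terms of the first summand have $q\leq l$, and hence degree at most $k+3l$. The terms of the second contain a factor of weight at least $k-2$ from $\Psi'-\Psi$, so they have $q\leq l+1$. The degree $k+3l+2$ is reached only by the term stated in (c).
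\end{proof}

\section{Degeneration of Converted Rays}
\label{section:degenerate}

The terms of highest degree in Lemma~\ref{top-degree} dominate $\EE_\gamma Q$ when $H_\gamma$ is nearly singular. This does not happen at a diameter. We therefore continue the identities between wave invariants algebraically to values $0<c_j<1$.

Fix $s\in\{1,2\}$. Let $\Res_N$ be the set of $\theta\in\,]0,\pi/2[\,\setminus\pi\QQ$ with
\begin{equation}
\label{resonance}
\tan(p\theta/2)=-\kappa\tan(s\theta/2).
\end{equation}
For $\theta\in\Res_N$ define $v(\theta)\in\RR^N$ by
\begin{equation}
\label{kernel}
\begin{aligned}
v_i&=\frac{\cos((i-p/2)\theta)}{\cos(p\theta/2)}&&\text{for $0\leq i\leq p$,}\\
v_{p+i}&=\frac{\cos((i-s/2)\theta)}{\cos(s\theta/2)}&&\text{for $0\leq i\leq s$.}
\end{aligned}
\end{equation}
The rays $\gamma^0$ and $\gamma^1$ have the same matrix \eqref{hessian}, which we call $H(c)$.

\begin{Lemma}
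\label{resonant-angles}
Every open subinterval of $]0,\pi/2[$ meets $\Res_N$ for all large even $N$. If $\theta\in\Res_N$, then the kernel of $H(\cos\theta)$ is spanned by $v(\theta)$, and $H_\gamma(\cos\theta)$ is invertible for every ray $\gamma\neq\gamma^0,\gamma^1$ in \eqref{invariants}.
\end{Lemma}

\begin{proof}
Equation \eqref{resonance} has a root between any two consecutive poles of its left side in $]0,\pi/2[$. For a root, the point $(X,Y)=(e^{\ii s\theta},e^{\ii p\theta})$ lies on the curve
$$
Y=\frac{(1-\kappa)X+1+\kappa}{(1+\kappa)X+1-\kappa},
$$
which does not depend on $N$. By the theorem of Ihara, Serre and Tate \cite{La}, an irreducible curve in $(\CC^*)^2$ with infinitely many points whose coordinates are roots of unity has an equation $X^jY^k=\text{const}$. Our curve has no such equation, since $Y$ has a zero at some $X\in\CC^*$. So only finitely many $\theta\in\pi\QQ\,\cap\,]0,\pi/2[$ solve \eqref{resonance} for any $N$. This proves the first claim.

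Let $c=\cos\theta$. The vector \eqref{kernel} annihilates \eqref{hessian} at $i\neq0,p$ by the addition theorem, and at $i=0,p$ by \eqref{resonance}. In the variables $\big(v_i,\,w_i(v_{i+1}-cv_i)/\sin\theta\big)$ the equation $H_\gamma(c)v=0$ has, for a chord of slowness $w$, the transfer matrix
$$
M_w=\begin{pmatrix}\cos\theta&w^{-1}\sin\theta\\-w\sin\theta&\cos\theta\end{pmatrix}.
$$
The kernel is the fixed space of the product of these matrices along $\gamma$. It is nontrivial if and only if the product has trace $2$. The matrix $M_1$ is a rotation. The matrix $M_\kappa^s$ is not, since $\sin s\theta\neq0$. Hence $M_\kappa^sM_1^p\neq I$, and the kernel of $H(c)$ is a line.

Now let $s=2$. The matrix $M_\kappa$ is a multiple of a rotation plus $\frac12(\kappa^{-1}-\kappa)\sin\theta$ times a reflection. Therefore
$$
\tr\big(M_\kappa M_1^{p_1}M_\kappa M_1^{p_2}\big)-\tr\big(M_\kappa^2M_1^p\big)=(\kappa-\kappa^{-1})^2\sin^2\theta\,\sin p_1\theta\,\sin p_2\theta .
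$$
The second trace is $2$, and the right side is nonzero because $\theta\notin\pi\QQ$.
\end{proof}

Let $J\in\CC^d$ be a finite list of numbers which begins with the independent numbers $c_1,c_2$. In the applications the rest of $J$ consists of the entries of $U^{\pm1}$ and of the $f_{e,\alpha}$ up to some order, for one body or for two bodies with the same $c$. That order does not depend on $N$. Let $V\subset\CC^d$ be the common zero set of all polynomials over $\KK$ which vanish at $J$. Since $\KK$ is algebraically closed, $V$ is irreducible. Elements of the ring $\KK[J]$ are regular functions on $V$, and a rational identity over $\KK$ which holds at $J$ holds on $V$.

Call a point of $V$ \emph{$N$-resonant} if it is a smooth point, the map $c=(c_1,c_2):V\to\CC^2$ is a submersion there, and $c_j=\cos\theta_j$ with $\theta_1,\theta_2\in\Res_N$. At such a point the kernel of $H_{\gamma^e}$ consists of the vectors $y(\zeta)$, $\zeta\in\CC^2$, with
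$$
y(\zeta)_i=\big(\zeta_1v_i(\theta_1),\ \zeta_2v_i(\theta_2)\big).
$$
We write $\zeta^\pm=(\zeta_1,\pm\zeta_2)$.

\begin{Proposition}
\label{specialization}
\emph{(a)} Every nonempty Zariski open subset of $V$ contains $N$-resonant points for all large even $N$.

\emph{(b)} For each ray in \eqref{invariants} let $Q_\gamma$ be a polynomial in $y$ with coefficients in $\KK[J]$. Suppose that
\begin{equation}
\label{relation}
\sum_\gamma|\det H_\gamma|^{-1/2}\,\EE_\gamma Q_\gamma=0\quad\text{at $J$.}
\end{equation}
Suppose that $Q_{\gamma^0}$ and $Q_{\gamma^1}$ have degree at most $2m$, where $m\geq1$, and let $Q^0,Q^1$ be their parts of degree $2m$. Then at every $N$-resonant point
$$
\sum_{e=0,1}\sum_\pm Q^e\big(y(\zeta^\pm)\big)=0\quad\text{for all $\zeta$.}
$$
\end{Proposition}

\begin{proof}
The map $c$ is dominant, because $c_1,c_2$ are independent. So it is a submersion on a nonempty Zariski open set of smooth points. The image of any nonempty Zariski open subset of $V$ contains a nonempty Zariski open subset of $\CC^2$, and hence a real rectangle in $]0,1[^2$. Lemma~\ref{resonant-angles} gives (a).

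For (b) put $Y=\EE_{\gamma^0}(Q_{\gamma^0}+Q_{\gamma^1})$. Form the product, over all choices of signs, of the expressions
$$
Y+\sum_{\gamma\neq\gamma^0,\gamma^1}\pm\big(\det H_{\gamma^0}/\det H_\gamma\big)^{1/2}\,\EE_\gamma Q_\gamma .
$$
The product is a rational function over $\KK$. By \eqref{relation} it vanishes at $J$, and so it vanishes on $V$. Thus, at every point of $V$ where all the Hessians are invertible,
$$
|Y|\leq\sum_{\gamma\neq\gamma^0,\gamma^1}\big|\det H_{\gamma^0}/\det H_\gamma\big|^{1/2}\,|\EE_\gamma Q_\gamma| .
$$
By Lemma~\ref{resonant-angles} the right side is bounded near an $N$-resonant point.

The matrix $H(c)$ is a real symmetric pencil whose derivative $W$ is positive definite. Its kernel at $\cos\theta_j$ is spanned by $v=v(\theta_j)$. Hence
$$
H(c)^{-1}=\frac{v\otimes v}{n_j(c-\cos\theta_j)}+O(1),\qquad n_j=Wv\cdot v>0 .
$$
Choose a local holomorphic section of $c:V\to\CC^2$ through the resonant point. Given $t_1,t_2>0$, approach the point within this section along $c_j=\cos\theta_j+\tau/(n_jt_j)$, $\tau\to0$. Since $Y$ stays bounded,
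$$
0=\lim\tau^mY=\frac{(\ii/2)^m}{m!}\big(t_1\partial_{\zeta_1}^2+t_2\partial_{\zeta_2}^2\big)^m\,(Q^0+Q^1)\big(y(\zeta)\big).
$$
As $t_1,t_2$ are arbitrary, the polynomial $(Q^0+Q^1)(y(\zeta))$ contains no monomial which is even in both variables. Its degree is even, so it is odd in $\zeta_2$.
\end{proof}

We now evaluate the polynomials of Lemma~\ref{top-degree} on the kernel. For $\alpha=(\alpha_1,\alpha_2)$ and $\theta_1,\theta_2\in\Res_N$ put
$$
\Sigma_\alpha^\pm=\sum_{i=0}^{N-1}(\pm1)^i(w_{i-1}+w_i)\,v_i(\theta_1)^{\alpha_1}v_i(\theta_2)^{\alpha_2}.
$$
We call such a sum \emph{rational} if it agrees, off a fixed algebraic curve in the $c$-plane, with an element of $\KK(c_1,c_2)$ which does not depend on $N$. We denote that element by the same symbol.

\begin{Lemma}
\label{sums}
Let $s=2$ and $|\alpha|\geq3$. Then $\Sigma_\alpha^-$ is rational and not identically zero. The same is true of $\Sigma_\alpha^+$ unless $\alpha_1$ and $\alpha_2$ are both even, in which case $\Sigma_\alpha^+>0$.

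Let $s=1$ and $|\alpha|=3$. Then $\Sigma_\alpha^-=0$, the sum $\Sigma_\alpha^+$ is rational, and $\Sigma_{(3,0)}^+$ is not identically zero.
\end{Lemma}

The proof is given in section~\ref{section:lemma}.

By \eqref{distance} the cubic part of $D$ is that of $-f_0-f_1$. Vertex $i$ of $\gamma^e$ lies on cap $i+e$ modulo $2$. Hence $\Phi_3(y(\zeta))=F^e(\zeta)$, where
\begin{equation}
\label{def-F}
F^e(\zeta)=-\frac12\sum_{|\alpha|=3}\Big((f_{0,\alpha}+f_{1,\alpha})\Sigma_\alpha^++(-1)^e(f_{0,\alpha}-f_{1,\alpha})\Sigma_\alpha^-\Big)\zeta^\alpha .
\end{equation}
By \eqref{normal-form} and \eqref{kernel}, at $y(\zeta)$ both covectors $\xi_0$ and $\xi_p$ have in normal coordinates the components
$$
\hat\zeta_j=(c_j-1)\zeta_j\ \text{ if $s=1$,}\qquad \hat\zeta_j=(c_j-1/c_j)\zeta_j\ \text{ if $s=2$.}
$$
Their Euclidean components are $U^{-T}\hat\zeta$ on cap $0$ and $U\hat\zeta$ on cap $1$. The two conversions occur on opposite caps if $s=1$, and both on cap $e$ if $s=2$. So Lemma~\ref{top-degree}(a) gives $a_{0,2}(y(\zeta))=CA^e(\zeta)$, where
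\begin{equation}
\label{def-A}
A^e(\zeta)=\hat\zeta\cdot\hat\zeta\ \text{ if $s=1$,}\qquad A^e(\zeta)=g_e\hat\zeta\cdot\hat\zeta\ \text{ if $s=2$.}
\end{equation}
The coefficients of $A^e$ and $F^e$ are rational functions on $V$ which do not depend on $N$. We may therefore evaluate them at $J$, that is, at the body itself. For even $l\geq0$ put
$$
M_{s,l}(\zeta)=\sum_{e=0,1}\sum_\pm A^e(\zeta^\pm)\,F^e(\zeta^\pm)^l .
$$

\begin{Proposition}
\label{moments}
\emph{(a)} Let a generic body have a diameter of length $L$. Then $\Theta$ is singular at $(N-1+\kappa)L$ for infinitely many even $N$.

\emph{(b)} Let two generic bodies have the same spectrum, the same $L$ and the same $c$. Then $M_{s,l}=M'_{s,l}$ for $s=1,2$ and all even $l$.
\end{Proposition}

\begin{proof}
We may scale so that $L=1$. In (b) the invariants \eqref{invariants} agree, so \eqref{relation} holds for $Q_\gamma=Q'_{\gamma,l+2}-Q_{\gamma,l+2}$ and every $N$. By Lemma~\ref{top-degree}(b) and Proposition~\ref{specialization}(b), $M'_{s,l}-M_{s,l}$ vanishes at all resonant points off a proper subvariety. By Proposition~\ref{specialization}(a) it vanishes on $V$, and hence at $J$.

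If (a) fails, then \eqref{relation} holds for $s=1$, $Q_\gamma=Q_{\gamma,2}$ and all large $N$. The same argument gives $M_{1,0}=0$. But $M_{1,0}=4\,\hat\zeta\cdot\hat\zeta\neq0$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:jets}}
\label{section:proof}

Let $\Omega$ and $\Omega'$ be generic bodies with the same spectrum, so that $\Theta=\Theta'$. We recover in turn the length of the diameter, the numbers $c_j$, the $3$-jets at its ends, and the higher Taylor coefficients.

\smallskip
\emph{The diameter.}
Let $L$ be the length of a diameter of $\Omega$. We may assume that no chord of $\Omega'$ is longer than $L$. By Propositions~\ref{moments}(a) and~\ref{trace-formula}, infinitely many of the numbers $(N-1+\kappa)L$ are periods of both bodies. Their ratios are irrational. So Lemma~\ref{normal-path} applies to both. In $\Omega$ the normal path is the diameter. Let $\ell$ be the length of the path in $\Omega'$.

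By \eqref{leading}, $\Theta$ is singular at $2L$ and at $2\ell$. Hence both numbers are periods of both bodies. By \eqref{periods} the least period in $\KK L$ is $2L$ for $\Omega$ and $2\ell$ for $\Omega'$. Thus $\ell=L$. Comparing \eqref{leading} at the times $2nL$ we find
\begin{equation}
\label{compare}
\det(I-\Poin'^n)^2=R^{4n}\det(I-\Poin^n)^2\qquad\text{for $n\geq1$,}
\end{equation}
where $R$ belongs to the path in $\Omega'$. Both sides are finite sums of geometric sequences in $n$, so the identity also holds for $n=-1$. The determinants are nonzero. They are even in $n$, because $\Poin$ and $\Poin'$ are symplectic. It follows that $R=1$. So the path in $\Omega'$ is a single chord of length $L$, and it is a diameter.

Normalize both bodies as in section~\ref{section:diameter}. By \eqref{hessian} the eigenvalues of $\Poin$ are $\mu_j^{\pm1}$, where $\mu_j+\mu_j^{-1}=4c_j^2-2$ and $\mu_1>\mu_2>1$. In the sequence
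$$
|\det(I-\Poin^n)|=\prod_j(\mu_j^n-2+\mu_j^{-n})
$$
the two largest bases are $\mu_1\mu_2$ and $\mu_1$. So \eqref{compare} gives $c'=c$.

\smallskip
\emph{The $3$-jets.}
Take $s=2$. By \eqref{def-F} and Lemma~\ref{sums}, the eight coefficients of $F^0,F^1$ arise from the cubic coefficients $f_{e,\alpha}$ by an invertible linear substitution over $\KK(c_1,c_2)$. So they are independent. In particular the four polynomials $F^e(\zeta^\pm)^2$ are distinct and nonzero. Apply Vandermonde's determinant in the field $\CC(\zeta)$ to the identities $M_{2,l}=M'_{2,l}$, $l=0,2,4,\dots$, of Proposition~\ref{moments}(b). Since $A^e\neq0$, the two bodies have the same set of four pairs
\begin{equation}
\label{pairs}
\big(A^e(\zeta^\pm),\ F^e(\zeta^\pm)^2\big).
\end{equation}

Reflecting $\Omega$ in the plane $x_3=1/2$ and replacing $U$ by $U^{-T}$ interchanges the two values of $e$. Changing the sign of a column of $U$ changes the sign of the corresponding $\zeta_j$. After such changes we have $A'^0=A^0$ and $F'^0=F^0$. By \eqref{def-A} this gives $g_0'=g_0$, and hence $g_1'=g_1$ and $A'^1=A^1$. Since $g_1$ is not diagonal, $A^1(\zeta^+)\neq A^1(\zeta^-)$. The remaining two pairs in \eqref{pairs} therefore give $F'^1=\pm F^1$.

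Suppose that $F'^1=-F^1$, and let $\alpha=(3,0)$. Adding the equation $F'^0=F^0$ we get
$$
(f'_{0,\alpha}+f'_{1,\alpha})\,\Sigma_\alpha^+=(f_{0,\alpha}-f_{1,\alpha})\,\Sigma_\alpha^- .
$$
On the other hand, the identity $M_{1,2}=M'_{1,2}$ at $\zeta_2=0$ and the case $s=1$ of Lemma~\ref{sums} give $f'_{0,\alpha}+f'_{1,\alpha}=\pm(f_{0,\alpha}+f_{1,\alpha})$. Together these equations contradict the independence of $c_1,c_2,f_{0,\alpha},f_{1,\alpha}$. So $F'^1=F^1$, and \eqref{def-F} shows that $f'_{e,\alpha}=f_{e,\alpha}$ whenever $|\alpha|=3$.

The matrix $UU'^{-1}$ is orthogonal, because $g_1'=g_1$. Apply it to the horizontal variables of $\Omega'$. This does not change the coefficients in normal coordinates, and it achieves $U'=U$. Now $f_e'$ and $f_e$ agree through order $3$.

\smallskip
\emph{The higher coefficients.}
Suppose that the Taylor series differ, and let $k\geq4$ be the least order at which they do. Keep $s=2$. Let $J$ contain the data of both bodies through order $k+9$. Each of the following conditions holds at $J$, and therefore they all hold on a nonempty Zariski open subset of $V$:
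\begin{itemize}
\item some $f'_{e,\alpha}-f_{e,\alpha}$ with $|\alpha|=k$ is nonzero;
\item $A^0$ and $A^1$ are nonzero, and the four $F^e(\zeta^\pm)^2$ are distinct and nonzero;
\item for $|\alpha|\in\{3,k\}$, the point $c$ lies off the exceptional curves of Lemma~\ref{sums}, and those $\Sigma_\alpha^\pm$ which are rational do not vanish.
\end{itemize}
Choose a resonant point in this subset. There all $\Sigma_\alpha^\pm$ with $|\alpha|=k$ are nonzero, since the remaining ones are positive.

Let $G^e(\zeta)$ be the value of $\Phi_k'-\Phi_k$ for the ray $\gamma^e$ at $y(\zeta)$. By \eqref{distance}, $D'-D$ equals $-(f_0'-f_0)-(f_1'-f_1)$ up to terms of order $k+1$. So $G^e$ is given by \eqref{def-F} with $|\alpha|=k$ and with $f'-f$ in place of $f$.

The invariants $I_{N,2,k+l}$ of the two bodies agree. By Lemma~\ref{top-degree}(c) and Proposition~\ref{specialization}(b), at the resonant point
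$$
\sum_{e=0,1}\sum_\pm A^e(\zeta^\pm)\,G^e(\zeta^\pm)\,F^e(\zeta^\pm)^l=0
$$
for the four values $l\in\{0,\dots,7\}$ with $k+l$ even. Vandermonde's determinant gives $G^0=G^1=0$. As the $\Sigma_\alpha^\pm$ are nonzero, all $f'_{e,\alpha}-f_{e,\alpha}$ with $|\alpha|=k$ vanish at the resonant point. This contradicts its choice, and Theorem~\ref{thm:jets} is proved.

\smallskip
If both boundaries are analytic, then $f_e'=f_e$ near $0$. The two support functions are analytic and agree on an open subset of $S^2$, so they are equal. With Proposition~\ref{residual} this proves Theorem~\ref{thm:main}.

\section{Proof of Lemma~\ref{sums}}
\label{section:lemma}

If $\alpha_1$ and $\alpha_2$ are even, then every term of $\Sigma_\alpha^+$ is nonnegative and the term $i=0$ is positive. If $s=1$, then $p$ is odd. The reflection $i\mapsto p-i$ then preserves $v_i$ and the weights and reverses $(-1)^i$, so $\Sigma_\alpha^-=0$.

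For the other cases let $k=|\alpha|$. Let $\vartheta\in\RR^k$ list $\theta_1$ and $\theta_2$ with multiplicities $\alpha_1$ and $\alpha_2$. Write $\langle\cdot\rangle$ for the average over $\varsigma\in\{\pm1\}^k$, and define odd polynomials in $t\in\RR^k$ by
\begin{align*}
E^+(t)&=\Big\langle\cot(\varsigma\cdot\vartheta/2)\,\IM\prod_l(1+\ii\varsigma_lt_l)\Big\rangle,\\
E^-(t)&=-\Big\langle\tan(\varsigma\cdot\vartheta/2)\,\IM\prod_l(1+\ii\varsigma_lt_l)\Big\rangle .
\end{align*}
We use $E^+$ only when some $\alpha_j$ is odd. In that case no $\varsigma\cdot\vartheta$ vanishes identically. So both expressions are defined off an algebraic curve in the $c$-plane.

Let $\sum'$ denote a sum over $0\leq i\leq p$ with the two end terms halved. Summing geometric series gives
\begin{align*}
{\sum}'\cos((i-p/2)\phi)&=\sin(p\phi/2)\cot(\phi/2),\\
{\sum}'(-1)^i\cos((i-p/2)\phi)&=-\sin(p\phi/2)\tan(\phi/2)\quad\text{if $p$ is even.}
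\end{align*}
We also have $\prod_l\cos(x\vartheta_l)=\langle\cos(x\,\varsigma\cdot\vartheta)\rangle$ and
$$
\frac{\sin(p\,\varsigma\cdot\vartheta/2)}{\prod_l\cos(p\vartheta_l/2)}=\IM\prod_l\big(1+\ii\varsigma_l\tan(p\vartheta_l/2)\big).
$$
Put $t_l=\tan(s\vartheta_l/2)$. By \eqref{resonance} and \eqref{kernel}, the compressional chords contribute $2E^\pm(-\kappa t)$ to $\Sigma_\alpha^\pm$. The same computation with $s$ in place of $p$ shows that the shear chords contribute $2\kappa E^\pm(t)$. Hence
\begin{equation}
\label{sum-formula}
\Sigma_\alpha^\pm=2\big(\kappa E^\pm(t)-E^\pm(\kappa t)\big).
\end{equation}
The right side does not depend on $N$. It is a rational function over $\KK$ of $e^{\ii\theta_1}$ and $e^{\ii\theta_2}$, and it is even in each $\theta_j$. So it belongs to $\KK(c_1,c_2)$. To see that it is not identically zero we may use arbitrary values of the $\theta_j$. Note that the terms linear in $t$ cancel in \eqref{sum-formula}.

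Let $s=2$ and let $\theta\to0$. For distinct indices $l,m,n$,
$$
\big\langle\varsigma_l\varsigma_m\varsigma_n\tan(\varsigma\cdot\vartheta/2)\big\rangle=\tfrac14\vartheta_l\vartheta_m\vartheta_n+O(|\theta|^5).
$$
The corresponding averages with five or more distinct indices are $O(|\theta|^5)$. Therefore
$$
\Sigma_\alpha^-=\frac{\kappa-\kappa^3}2\sum_{l<m<n}\vartheta_l^2\vartheta_m^2\vartheta_n^2+O(|\theta|^8).
$$
This is not identically zero, since $k\geq3$ and $\kappa>1$. If $\alpha_j$ is odd, then the substitution $\theta_j\mapsto\theta_j+\pi$ leaves $t$ unchanged and shifts every $\varsigma\cdot\vartheta$ by an odd multiple of $\pi$. It turns $E^-$ into $E^+$. So $\Sigma_\alpha^+$ is not identically zero either.

Finally let $s=1$ and $\alpha=(3,0)$. With $t=\tan(\theta_1/2)$, formula \eqref{sum-formula} gives
$$
\Sigma_\alpha^+=\frac{\kappa-\kappa^3}2\,t^3\Big(3\cot\frac{\theta_1}2-\cot\frac{3\theta_1}2\Big)=2(\kappa^3-\kappa)\,\frac{c_1-1}{2c_1+1},
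$$
which is not identically zero.

\end{document}
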